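\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\eps{\varepsilon}
\def\ka{\kappa}
\def\vs{\varsigma}
\def\vt{\vartheta}
\def\na{\nabla}
\def\pa{\partial}
\def\les{\lesssim}
\def\cO{\mathcal O}
\def\cL{\mathcal L}
\def\cC{\mathcal C}
\def\cV{\mathcal V}
\def\cH{\mathcal H}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\fd{\mathfrak d}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Two-fluid limits of the Landau system]{The two-fluid limits of the Vlasov-Poisson-Landau and Vlasov-Maxwell-Landau systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive two-fluid plasma models from the two-species Landau-Coulomb system, with ion-electron collisions retained in full. The Knudsen number $\ka$ and the square root $\eps$ of the mass ratio go to zero together. When $\eps/\ka$ is fixed, the limit is the two-temperature Braginskii system, with magnetized electron heat conduction, Ohm's law, the thermoelectric effect and Landau's temperature relaxation. When $\eps=\ka^\alpha$, the limit is the Euler-Poisson system for ions if $\alpha>1$, and a one-fluid system if $\alpha<1$. Every smooth solution of these systems on the torus, of any size, is a limit of nonnegative kinetic solutions on any compact interval on which it exists.
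\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A collisional plasma is usually described as two fluids, in which the ions and the electrons each have their own density, velocity and temperature. The standard closure is that of Spitzer and H\"arm \cite{SH} and Braginskii \cite{Br}. At a fixed mass ratio, however, frequent collisions force the two species to share one velocity and one temperature; see \cite{LWW} for the resulting limit theorem. Two fluids survive only because electrons are light, and so exchange little energy with the ions that they hit. Degond and Lucquin-Desreux \cite{DL1,DL2} turned this into a systematic expansion, in which the Knudsen number is the square root of the mass ratio. Graille, Magin and Massot \cite{GMM} treat magnetized plasmas in the same scaling. All of these derivations are formal.

The rigorous compressible limits for the Landau operator known to us concern one species \cite{DYY,LLXZ,OWX}. They follow the work of Caflisch \cite{Ca} and of Guo and Jang \cite{GJ} on the Boltzmann operator. The Euler-Poisson system for ions has been obtained from kinetic models in which the electrons are already replaced by the Maxwell-Boltzmann relation \cite{CKS,LW,YZW}. That relation was studied in \cite{BGNS} without ion-electron collisions. Flynn and Guo \cite{FG} justified it for the full two-species Vlasov-Poisson-Landau system, for short times and with Knudsen number one. They presented this as a first step, and left open the derivation of a two-fluid model. A joint limit with small mass ratio was recently proved for a neutral gas carrying heavy particles \cite{LX}.

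In this paper we derive the Euler-Poisson system for ions directly from the system of \cite{FG}. We also derive the Braginskii system, which governs the transition between the ion model and the one-fluid model. To our knowledge, neither had been obtained rigorously from a kinetic equation with ion-electron Coulomb collisions.

\subsection{The rescaled system and its fluid limits}
We use the scaling of \cite{FG} for singly charged ions, and add a magnetic field. Let $x\in\mathbf T^3$, let $v$ be the ion velocity, and let $\xi$ be the electron velocity multiplied by $\eps=(m_-/m_+)^{1/2}$. The distribution functions solve
\begin{equation}\label{kin}
\begin{aligned}
\{\pa_t+\cV_+\}F_+&=\ka^{-1}\{Q(F_+,F_+)+Q_{-+}(F_-,F_+)\},\\
\{\pa_t+\cV_-\}F_-&=(\eps\ka)^{-1}\{Q(F_-,F_-)+Q_{+-}(F_+,F_-)\},
\end{aligned}
\end{equation}
where
\[
\cV_+=v\cdot\na_x+(E+v\times B)\cdot\na_v,\qquad
\cV_-=\eps^{-1}\{\xi\cdot\na_x-(E+\eps^{-1}\xi\times B)\cdot\na_\xi\}.
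\]
With $\Phi(z)=|z|^{-1}(I-z\otimes z/|z|^2)$, the collision operators are
\begin{align*}
Q(H,F)&=\na_v\cdot\int\Phi(v-v')\{H(v')\na F(v)-F(v)\na H(v')\}dv',\\
Q_{-+}(H,F)&=\na_v\cdot\int\Phi(\xi-\eps v)\{\eps H(\xi)\na F(v)-F(v)\na H(\xi)\}d\xi,\\
Q_{+-}(H,F)&=\na_\xi\cdot\int\Phi(\xi-\eps v)\{H(v)\na F(\xi)-\eps F(\xi)\na H(v)\}dv.
\end{align*}
Let $n_\pm=\int F_\pm$ and $J=J[F]=\int vF_+-\eps^{-1}\int\xi F_-$. The fields satisfy
\begin{gather}
\pa_tE-c\,\na\times B=-4\pi\Pi J,\qquad \pa_tB+\na\times E=0,\label{field}\\
\na\cdot E=4\pi(n_+-n_-),\qquad\na\cdot B=0.\label{gauss}
\end{gather}
We treat two cases at once. In the \emph{Maxwell case}, $c=1$ and $\Pi$ is the identity. In the \emph{Poisson case}, $c=0$, $\Pi=\na\Delta^{-1}\na\cdot$, and $E=-\na\phi$. Then $B$ is a given static field, and $B=0$ gives the system of \cite{FG}.

We now describe the limits. Put $\lambda=\eps/\ka$. The fluid variables are the densities $n_\pm$, the temperatures $\theta_\pm$ and the ion velocity $u$. We write $p_\pm=n_\pm\theta_\pm$, $D_t=\pa_t+u\cdot\na$ and $E'=E+u\times B$. The \emph{Braginskii system} consists of \eqref{field}--\eqref{gauss}, with $J=(n_+-n_-)u-j$, and
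\begin{equation}\label{brag}
\begin{aligned}
&\pa_tn_++\na\cdot(n_+u)=0,\qquad \pa_tn_-+\na\cdot(n_-u+j)=0,\\
&n_+D_tu+\na(p_++p_-)=(n_+-n_-)E+J\times B,\\
&\tfrac32D_tp_++\tfrac52p_+\na\cdot u=\mathcal Q,\\
&\tfrac32D_tp_-+\tfrac52p_-\na\cdot u+\na\cdot(q+\tfrac52\theta_-j)+j\cdot E'=-\mathcal Q.
\end{aligned}
\end{equation}
Thus the electron velocity is $u+j/n_-$. The closure is
\begin{equation}\label{closure}
\mathcal Q=\lambda\sqrt{\frac8\pi}\,n_+n_-\frac{\theta_--\theta_+}{\theta_-^{3/2}},\qquad
\binom{j}{q/\theta_-}=-\frac{p_-}{\lambda}\,\mathbb K\,\mathsf X,\qquad
\mathsf X=\binom{\na\ln p_-+E'/\theta_-}{\na\ln\theta_-}.
\end{equation}
To define the $6\times6$ transport matrix $\mathbb K$, let
\[
\mu(z)=(2\pi)^{-3/2}e^{-|z|^2/2},\qquad Lg=-Q(\mu,g)-Q(g,\mu),\qquad \Psi=\Big(z,\ \frac{|z|^2-5}{2}z\Big).
\]
Then $\mathbb K_{ml}=\int\mu\Psi_mh_l\,dz$, where $h_l$ is the odd solution of the Spitzer problem
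\begin{equation}\label{spitzer}
\theta_-^{-3/2}\{n_-L(\mu h_l)-n_+\na\cdot(\mu\Phi\na h_l)\}-\lambda^{-1}\mu\,(z\times B)\cdot\na h_l=\mu\Psi_l .
\end{equation}
Lemmas \ref{inverse} and \ref{coeff} show that $\mathbb K$ is a well-defined smooth function of $(n_\pm,\theta_-,B/\lambda)$, with positive definite symmetric part. Ion viscosity and ion heat conduction are of order $\ka$, and do not appear in the limit.

The \emph{Euler-Poisson system for ions} has a spatially constant electron temperature $\theta_-=\Theta(t)$, and $n_-=e^{\phi/\Theta}$:
\begin{equation}\label{ion}
\begin{aligned}
&\pa_tn_++\na\cdot(n_+u)=0,\qquad n_+D_tu+\na p_+=-n_+\na\phi,\\
&\tfrac32D_tp_++\tfrac52p_+\na\cdot u=0,\qquad-\Delta\phi=4\pi(n_+-e^{\phi/\Theta}),\\
&\frac d{dt}\int_{\mathbf T^3}\Big\{\frac32\Theta e^{\phi/\Theta}+\frac12n_+|u|^2+\frac32p_++\frac{|\na\phi|^2}{8\pi}\Big\}dx=0 .
\end{aligned}
\end{equation}
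Finally, the \emph{one-fluid system} has $\theta_+=\theta_-$. With $p=p_++p_-$ and $J=(n_+-n_-)u$, it consists of \eqref{field}--\eqref{gauss} and
\begin{equation}\label{one}
\pa_tn_\pm+\na\cdot(n_\pm u)=0,\qquad n_+D_tu+\na p=(n_+-n_-)E',\qquad\tfrac32D_tp+\tfrac52p\na\cdot u=0 .
\end{equation}

\subsection{Main result}
Let $M[n,u,\theta](v)=n\theta^{-3/2}\mu((v-u)/\sqrt\theta)$ and $\sigma=\Phi*\mu$. For a nonnegative matrix $A$, write $|p|_A^2=p\cdot Ap$. For a function of $v$ or of $\xi$, set
\[
\|R\|_k=\|\jb v^kR\|_{L^2},\qquad |R|_k^2=\|R\|_k^2+\int\jb v^{2k}|\na R|_\sigma^2\,dv .
\]
By a solution of \eqref{kin}--\eqref{gauss} on $[0,T]$ we mean a weak solution with $(E,B)\in C_tH^3_x$, such that $F_\pm$ lies in $C_tH^3_x$ for the norm $\|\cdot\|_7$ and in $L^2_tH^3_x$ for the norm $|\cdot|_7$. Up to the choice of weights, this is the class used in \cite{FG}.

\begin{theorem}\label{main}
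Consider one of the following regimes.
\begin{enumerate}
\item[(B)] $\eps=\lambda\ka$ with $\lambda>0$ fixed, in the Poisson or the Maxwell case. The fluid system is \eqref{brag}--\eqref{closure}.
\item[(I)] $\eps=\ka^\alpha$ with $\alpha>1$, in the Poisson case with $B=0$. The fluid system is \eqref{ion}.
\item[(O)] $\eps=\ka^\alpha$ with $0<\alpha<1$, in the Poisson or the Maxwell case. The fluid system is \eqref{one}.
\end{enumerate}
Let $(n^0_\pm,u^0,\theta^0_\pm,E^0,B^0)$ be any $C^\infty$ solution of the fluid system on $[0,T]\times\mathbf T^3$, with $n^0_\pm,\theta^0_\pm>0$. Let $\gamma=\frac15$ in regime (B), and $\gamma=\min\{1,\frac\alpha5,|\alpha-1|\}$ otherwise. Then for all small $\ka$ there is a solution of \eqref{kin}--\eqref{gauss} on $[0,T]$, with $F_\pm\ge0$, such that uniformly in $(t,x)$,
\begin{equation}\label{conv1}
\|F_+-M[n_+^0,u^0,\theta_+^0]\|_7+\|F_--M[n_-^0,0,\theta_-^0]\|_7+\|(E-E^0,B-B^0)\|_{H^3_x}\les\ka^\gamma .
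\end{equation}
The electron particle and energy fluxes converge as well:
\begin{equation}\label{conv2}
\Big|\frac1\eps\int\xi F_--(n_-^0u^0+j^0)\Big|+\Big|\frac1\eps\int\xi\frac{|\xi|^2}2F_--q^0-\frac52\theta_-^0(n_-^0u^0+j^0)\Big|\les\ka^\gamma .
\end{equation}
Here $(j^0,q^0)$ is given by \eqref{closure} in regime (B), by \eqref{ell} below in regime (I), and is zero in regime (O).
\end{theorem}

\begin{remark}
No smallness is assumed. The two temperatures may have any ratio and any spatial variation that the fluid system allows. Smooth fluid solutions exist for short times by the standard theory of symmetric hyperbolic and hyperbolic-parabolic systems; the relevant structure is displayed in Lemma \ref{fluid}.

As in \cite{Ca,GJ,LLXZ}, the kinetic data are well prepared. The proof applies to all nonnegative data that satisfy \eqref{gauss} and lie within a high power of $\ka$ of the datum that we construct. We do not treat initial layers, and $\gamma$ is not claimed to be optimal. The Debye length, and the speed of light in the Maxwell case, are held fixed.
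\end{remark}

\subsection{Methodology and outline}
We build an approximate solution of arbitrary order and prove that it is stable. Each step meets an obstacle that is absent for one species.

The first is that $Q_{+-}$ tends to the Lorentz operator, which is singular at $\xi=0$, and each further power of $\eps$ in its expansion is more singular. We therefore do not use a Hilbert series. We invert the linearized operator at positive $\eps$, in spaces with one velocity derivative and any number of derivatives $\eps\na_\xi$. We then run an iteration which gains $\ka^\gamma$ at each step. The limit $\eps\to0$ is taken only in finitely many transport coefficients.

The second is stability. The background is not a collisional equilibrium, and the electrons are transported at speed $1/\eps$. Fast electrons run away, since the field beats the Coulomb drag when $|\xi|\gg\ka^{-1/2}$. We use a single $L^2$ estimate with weight $1/(M+\eta m)$, where $M$ is the local Maxwellian, $m$ decays polynomially, and $\eta$ is a large power of $\ka$. On the Maxwellian part, the singular transport term is odd in velocity, while the undamped electron modes are even. For the electrons, $m$ is so flat that runaway costs nothing. For the ions, $m$ is steep enough that the drag has a good sign.

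Treating the core and the tail with different weights goes back to \cite{Ca}, and polynomial weights for the Landau operator appear in \cite{CM}. We take the frame of the ions from \cite{GMM}, and the hierarchy of weights in Section \ref{s:proof} from \cite{Guo12}. The bound \eqref{FGbound} and the damping of electron momentum in Lemma \ref{coercive} come from \cite{FG}.

Section \ref{s:formal} rewrites the equations, and Section \ref{s:prelim} studies the collision operators. Section \ref{s:approx} constructs the approximate solution. Section \ref{s:stab} proves linear stability, and Section \ref{s:proof} proves the theorem. Throughout,
\[
\rho=\min\{\eps,\ka\},\qquad\vs=\max\{\eps,\ka\},\qquad\vt=\ka^\gamma,
\]
so that $\rho\vs=\eps\ka$ and $\ka+\eps^{1/5}\les\vt$. Implicit constants are independent of $\ka$, which is always small.

\section{Formal analysis}\label{s:formal}

The identities in this section are exact. Their terms are estimated in Section \ref{s:approx}.

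\subsection{The equations in the frame of the ions}
Given fluid variables, put
\[
w=\frac{v-u}{\sqrt{\theta_+}},\qquad z=\frac{\xi-\eps u}{\sqrt{\theta_-}},\qquad\tau=\frac{\theta_-}{\theta_+},\qquad\eps'=\frac\eps{\sqrt\tau},
\]
and write
\begin{equation}\label{ansatz}
F_\pm=n_\pm\theta_\pm^{-3/2}f_\pm,\qquad f_+=\mu(w)+\ka g_+(t,x,w),\qquad f_-=\mu(z)+\rho g_-(t,x,z).
\end{equation}
Let $P_+$ be the projection onto $\mu\,\mathrm{span}\{1,w,|w|^2\}$ that preserves these five moments. Let $P_-$ be the analogous projection onto $\mu\,\mathrm{span}\{1,|z|^2\}$. We require $P_\pm g_\pm=0$. Then \eqref{kin} becomes
\begin{equation}\label{norm}
\begin{aligned}
\ka\mathcal T_+f_+&=\nu_+Q(f_+,f_+)-\nu_{-+}\na_w\cdot\int\mathcal J\,dz,\\
\ka\mathcal T_-f_--\lambda^{-1}(z\times B)\cdot\na_zf_-&=\nu_-Q(f_-,f_-)+\nu_{+-}\na_z\cdot\int\mathcal J\,dw .
\end{aligned}
\end{equation}
Here $\nu_\pm=n_\pm\theta_\pm^{-3/2}$, $\nu_{+-}=n_+\theta_-^{-3/2}$, $\nu_{-+}=n_-\theta_+^{-1/2}\theta_-^{-1}$, and
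\begin{equation}\label{flux}
\begin{aligned}
\mathcal J&=\Phi(z-\eps'w)\{f_+\na f_--\eps'\tau f_-\na f_+\}\\
&=\Phi(z-\eps'w)\big\{\rho f_+(\na+z)g_--\eps'f_-\big((1-\tau)w\mu(w)+\ka(\tau\na+w)g_+\big)\big\}.
\end{aligned}
\end{equation}
The second line uses $\Phi(y)y=0$. The operators $\mathcal T_\pm$ are of first order. Their coefficients are polynomial in velocity, and smooth in $\eps$, the fluid variables and their first derivatives. In particular, with $D=\eps D_t+\sqrt{\theta_-}\,z\cdot\na_x$,
\[
\mathcal T_-f=Df+fD\ln(n_-\theta_-^{-3/2})-\{\tfrac12zD\ln\theta_-+\theta_-^{-1/2}(\eps Du+E')\}\cdot\na_zf ,
\]
so that
\begin{equation}\label{Tmu}
\mathcal T_-\mu=\sqrt{\theta_-}\,\mu\Psi\cdot\mathsf X+\eps\mu\Big\{D_t\ln n_-+\frac{|z|^2-3}2D_t\ln\theta_-+\theta_-^{-1/2}z\cdot Du\Big\}.
\end{equation}

For scalar or vector valued $H$, define
\[
A^\eps[H](z)=\int\Phi(z-\eps w)H(w)\,dw=\eps^{-1}(\Phi*H)(z/\eps),\qquad A^\eps=A^\eps[\mu],\qquad A^0=\Phi .
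\]
The linearized electron operator is
\begin{equation}\label{calL}
\cL g=\nu_-Lg-\nu_{+-}\na\cdot\{A^{\eps'}(\na+z)g\}-\lambda^{-1}(z\times B)\cdot\na g .
\end{equation}
Dividing the two lines of \eqref{norm} by $\ka$ and $\rho$, we get
\begin{align}
\nu_+Lg_+&=-\mathcal T_+f_++\ka\nu_+Q(g_+,g_+)-\ka^{-1}\nu_{-+}\na_w\cdot\int\mathcal J\,dz,\label{gplus}\\
\cL g_-&=-\tfrac\ka\rho\mathcal T_-\mu-\ka\mathcal T_-g_-+\rho\nu_-Q(g_-,g_-)+\ka\nu_{+-}\na\cdot\{A^{\eps'}[g_+](\na+z)g_-\}\notag\\
&\quad+\nu_{+-}\na\cdot\big\{\tfrac{\eps'}\rho(1-\tau)f_-A^{\eps'}[\na\mu]-\tfrac{\eps'\ka}\rho f_-A^{\eps'}[(\tau\na+w)g_+]\big\}.\label{gminus}
\end{align}

\subsection{The moment equations}\label{s:mom}
Let $r_\pm$ be the left side minus the right side of \eqref{kin}, for $F_\pm$ of the form \eqref{ansatz}. Consider
\begin{equation}\label{mom}
\int r_+,\quad\int r_-,\quad\int(v-u)r_++\eps\int\xi r_-,\quad\int\frac{|v-u|^2}2r_+,\quad\int\frac{|\xi-\eps u|^2}2r_- .
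\end{equation}
The friction forces cancel in the third expression. Integration by parts shows that \eqref{mom} are the residuals of the five equations \eqref{brag}, with two changes. First, $j,q,\mathcal Q$ are replaced by their kinetic values
\begin{equation}\label{kinflux}
\binom{j^{\rm k}}{q^{\rm k}/\theta_-}=\frac\rho\eps n_-\sqrt{\theta_-}\int\Psi g_-\,dz,\qquad\mathcal Q^{\rm k}=\frac{\nu_{-+}p_+}\ka\iint w\cdot\mathcal J\,dw\,dz .
\end{equation}
Second, the last three residuals contain, respectively, the additional terms
\begin{equation}\label{extra}
\begin{gathered}
\na\cdot(\pi_++\pi_-)+\eps^2\{\pa_t(n_-u+j^{\rm k})+\na\cdot(n_-u\otimes u+u\otimes j^{\rm k}+j^{\rm k}\otimes u)\},\\
\na\cdot q_++\pi_+:\na u,\qquad\qquad\pi_-:\na u+\eps^2j^{\rm k}\cdot D_tu .
\end{gathered}
\end{equation}
Here $\pi_+=\ka p_+\int w\otimes w\,g_+$, $\pi_-=\rho p_-\int z\otimes z\,g_-$ and $q_+=\frac\ka2p_+\sqrt{\theta_+}\int w|w|^2g_+$.

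The three regimes are now visible. To leading order, \eqref{gminus} is the Spitzer problem. So electron diffusion has strength $1/\lambda$, while heat exchange has strength $\lambda$. If $\lambda\to0$, then $\mathsf X\to0$, which is the Maxwell-Boltzmann relation. If $\lambda\to\infty$, the temperatures coincide.

\section{Preliminaries}\label{s:prelim}

\subsection{Bounds on the collision operators}
The matrix $\sigma(v)$ has an eigenvalue $\sim\jb v^{-3}$ in the direction $v$, and a double eigenvalue $\sim\jb v^{-1}$ on $v^\perp$ \cite{DLe,Guo02}. Hence $A^\eps(z)$ has tangential eigenvalue $\sim(|z|+\eps)^{-1}$, and
\begin{equation}\label{Aeps}
|A^\eps(z)|\les(|z|+\eps)^{-1},\qquad|z|^2_{A^\eps}\les\eps^2(|z|+\eps)^{-1}.
\end{equation}
By \cite[Lemma 3.2]{FG}, we have $\Phi*|H|\les\|H\|_5\,\sigma$ as quadratic forms. By Cauchy-Schwarz and scaling,
\begin{equation}\label{FGbound}
|p\cdot(\Phi*H)p'|\les\|H\|_5|p|_\sigma|p'|_\sigma,\qquad|p\cdot A^\eps[H]p'|\les\|H\|_5|p|_{A^\eps}|p'|_{A^\eps}.
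\end{equation}
Applying this to Maxwellians, for an affine map and for its inverse, gives $\sigma(u+\sqrt\theta v)\sim\sigma(v)$. Thus $\Phi*M\sim\sigma$ and $A^\eps[M]\sim A^\eps$ for Maxwellians with parameters in a compact set.

Put $A_-=A^\eps(\xi)$ and $A_+=\eps^2\sigma(\eps v)$. Then \eqref{FGbound} gives
\begin{equation}\label{tri}
\begin{aligned}
|\langle Q(H,R),\psi\rangle|&\les\int|\na\psi|_\sigma\{\|H\|_5|\na R|_\sigma+\|\na H\|_5|R|\},\\
|\langle Q_{+-}(H,R),\psi\rangle|&\les\int|\na\psi|_{A_-}\{\|H\|_5|\na R|_{A_-}+\|\na H\|_5\,\eps(|\xi|+\eps)^{-1/2}|R|\},\\
\eps|\langle Q_{-+}(H,R),\psi\rangle|&\les\int|\na\psi|_{A_+}\{\|H\|_5|\na R|_{A_+}+\|\na H\|_5|R|\}.
\end{aligned}
\end{equation}
We will also use $\pa_i\pa_j\Phi_{ij}=-8\pi\delta_0$.

Let $h^\perp$ and $h^\flat$ be the parts of $h$ that are orthogonal in $L^2(\mu)$ to $\{1,z,|z|^2\}$ and to $\{1,|z|^2\}$, respectively. Set $|h|_\mu^2=\int\mu(|\na h|_\sigma^2+\jb z^{-1}h^2)$. The form $\langle L(\mu h),h'\rangle$ is symmetric and bounded for this norm. The coercivity theorem of \cite{DLe,Guo02} states that
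\begin{equation}\label{guo}
\langle L(\mu h),h\rangle\gtrsim|h^\perp|_\mu^2 .
\end{equation}
The next lemma is a variant of \cite[Lemma 5.6]{FG}.

\begin{lemma}\label{coercive}
For $0\le\eps\le1$,
\[
|h^\flat|_\mu^2\les\langle L(\mu h),h\rangle+\int\mu|\na h|^2_{A^\eps}+\eps^2\int\mu(h-h^\flat)^2 .
\]
\end{lemma}
\begin{proof}
Write $h=h^\perp+b\cdot z+b_0+b_4|z|^2$. On the annulus $1\le|z|\le2$, we have $|A^\eps|\les1$ and $|z|_{A^\eps}\les\eps$, and the integral of $|b|^2_{A^\eps}$ is $\gtrsim|b|^2$. Since $b=\na h-\na h^\perp-2b_4z$, the claim follows from \eqref{guo}.
\end{proof}

\subsection{The linearized electron operator}
For $\frac12<s<1$, define
\[
\|g\|^2_{\cH^1_s}=\int\mu^{-2s}(g^2+|\na g|^2_{I+A^\eps}),\qquad
\|S\|^2_{\cH^{-1}_s}=\inf_{S=S_0+\na\cdot S_1}\int\mu^{-2s}(S_0^2+|S_1|^2_{(I+A^\eps)^{-1}}).
\]
Polynomial weights can be absorbed by increasing $s$. Let $\cX_-$ be the space with seminorms $\|(\eps\na)^lg\|_{\cH^1_s}$, for all $l\ge0$ and $s<1$. Define $\cY_-$ in the same way from $\cH_s^{-1}$. For $\eps=1$ these two spaces coincide, and we call that space $\cX_+$. Below, continuity always means continuity uniformly in $\eps$.

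\begin{lemma}\label{maps}
Let $p$ be a polynomial, $g,g'\in\cX_-$, and let $H$ be a Schwartz function or vector field. The expressions
\[
pg,\quad p\na g,\quad Q(g,g'),\quad\na\cdot\{A^\eps[H](\na+z)g\},\quad\na\cdot(gA^\eps[H]),\quad\eps^{-1/2}\na\cdot(\mu A^\eps[\na H])
\]
are continuous linear or bilinear maps into $\cY_-$. Moreover $\|A^\eps[\na H]\|_{L^2}\les\eps^{1/2}$.
\end{lemma}
\begin{proof}
Since $\eps\pa_iA^\eps[H]=A^\eps[\pa_iH]$, derivatives $\eps\na$ produce expressions of the same types. So it suffices to bound each one in $\cH^{-1}_s$. The first two are clear. The third and fourth follow from \eqref{FGbound} and \eqref{Aeps}. The fifth follows from $|A^\eps[H]|\les|z|^{-1}$ and Hardy's inequality. Finally,
\[
|A^\eps[\na H](z)|=\eps\Big|\int(\na\cdot\Phi)(z-\eps w)H(w)\,dw\Big|\les\eps(|z|+\eps)^{-2},
\]
and the right side has $L^2$ norm $O(\eps^{1/2})$.
\end{proof}

Note that $A^{\eps'}[H]=A^\eps[\tau^{3/2}H(\sqrt\tau\,\cdot)]$. So the lemma also covers $A^{\eps'}[H]$ and its derivatives in $\tau$.

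\begin{lemma}\label{inverse}
Let $(\nu_-,\nu_{+-},\tau,B/\lambda)$ range over a compact subset of $(0,\infty)^3\times\mathbf R^3$, and let $\eps\ge0$ be small. For each $S\in\cY_-$, there is a unique $g=:\cL^{-1}S\in\cX_-$ with
\[
P_-g=0,\qquad(I-P_-)(\cL g-S)=0 .
\]
The map $\cL^{-1}:\cY_-\to\cX_-$ and all its derivatives in the parameters are continuous. In the same way, $L$ has a continuous inverse $L^{-1}:\cX_+\to\cX_+$ modulo $P_+$.
\end{lemma}
For $\eps=0$, the equation is meant in weak form, with test functions in $\mu^{-1}\cX_-$.
\begin{proof}
\textbf{Step 1 (existence):} Multiply the magnetic term by a radial cutoff. It is then bounded and antisymmetric in $h=g/\mu$. Consider the Hilbert space of functions with $h=h^\flat$ and squared norm $|h|_\mu^2+\int\mu|\na h|_{A^\eps}^2$. By Lemma \ref{coercive}, the form $\langle\cL(\mu h),h'\rangle$ is coercive there. The Lax-Milgram theorem gives a solution, bounded by $\|S\|_{\cH_s^{-1}}$ for any $s>\frac12$. We have $\cL g=S+P_-(\cL g-S)$, and the two coefficients of the last term obey the same bound. We include that term in $S$.

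\textbf{Step 2 (weights):} Let $\omega=(\mu^{2s}+\iota\mu)^{-1/2}$ with $0<\iota<1$, and let $f=\omega g$. Then $\na\omega=\tilde s(z)z\omega$ with $\frac12\le\tilde s\le s$. Test the equation with $\omega^2g$. The magnetic term vanishes. With $\mathsf A=\nu_-\sigma+\nu_{+-}A^{\eps'}$, the local part of $\cL$ gives
\[
\int(\na f+\tilde szf)\cdot\mathsf A(\na f+(1-\tilde s)zf)=\int|\na f|^2_{\mathsf A}+\Big\{\tilde s(1-\tilde s)|z|^2_{\mathsf A}-\frac12\na\cdot(\mathsf Az)\Big\}f^2 .
\]
For $|z|\ge1$, we have $|z|^2_{\mathsf A}\gtrsim\jb z^{-1}$. Also
\[
\na\cdot(\mathsf Az)=8\pi\{\nu_-\mu(z)+\nu_{+-}\mu(z/\eps')/\eps'\}\les|z|^{-1}\mu^{1/2},
\]
where the second term is absent if $\eps=0$. The remaining part of $\cL g$ is $-\nu_-$ times
\[
Q(g,\mu)=(\Phi*g):\na^2\mu+8\pi\mu g .
\]
The negative multiples of $f^2$ are absorbed for large $|z|$. For bounded $|z|$, they are controlled by Step 1 and Hardy's inequality. Step 1 also controls $\|\Phi*g\|_{L^\infty}$. Therefore, for $s<s'<1$,
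\[
\int|\na f|_{\mathsf A}^2+\jb z^{-1}f^2\les\|S\|^2_{\cH^{-1}_{s'}} .
\]
Let $\iota\to0$, and remove the cutoff by weak compactness. We get a solution in $\bigcap_s\cH^1_s$, which is unique there by coercivity. It follows that for every $g$ in this class, and $s<s'$,
\begin{equation}\label{apriori}
\|g\|_{\cH^1_s}\les\|\cL g\|_{\cH^{-1}_{s'}}+\|P_-g\|_{L^2}.
\end{equation}

\textbf{Step 3 (derivatives):} The commutator $[\eps\pa_i,\cL]g$ is a sum of terms listed in Lemma \ref{maps}. So it is bounded in $\cH_s^{-1}$ by $\|g\|_{\cH^1_{s'}}$. The same holds for the difference quotients that approximate $\eps\pa_i$. Applying \eqref{apriori} to them, and arguing by induction, bounds $(\eps\na)^lg$. By Lemma \ref{maps}, $\cL:\cX_-\to\cY_-$ is smooth in the parameters. The resolvent identity then gives the same for $\cL^{-1}$.

For $L$, repeat the proof with \eqref{guo}, omitting the last two terms of \eqref{calL}.
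\end{proof}

\subsection{The transport coefficients}
Let $\mathbb K^\eps_{ml}=\int\Psi_m\cL^{-1}(\mu\Psi_l)\,dz$. Since $\cL$ preserves parity, $\cL^{-1}(\mu\Psi_l)$ is odd, and it solves $\cL g=\mu\Psi_l$ without projection. In particular, \eqref{spitzer} is solvable and $\mathbb K^0=\mathbb K$.

\begin{lemma}\label{coeff}
The matrix $\mathbb K$ is smooth, with positive definite symmetric part. On compact sets of parameters, $\mathbb K^\eps-\mathbb K=O(\eps^{1/5})$ in every $C^m$ norm.
\end{lemma}
\begin{proof}
Positivity follows from coercivity, and Lemma \ref{inverse} gives uniform $C^m$ bounds. By interpolation, it is enough to prove $|\mathbb K^\eps-\mathbb K|\les\eps^{1/4}$.

Let $\cL^0$ be the operator at $\eps=0$. Let $\cL(\mu h)=\mu\Psi_l$, and let $h'$ solve \eqref{spitzer} with $B$ replaced by $-B$ and with source $\mu\Psi_m$. This is the adjoint problem, so $\mathbb K_{ml}=\int\mu\Psi_lh'$. Put $a=\eps^{1/2}$. Both $h$ and $h'$ are odd, and so have zero mean on spheres. The Poincar\'e inequality on spheres and the tangential lower bound for $A^\eps$ give
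\begin{equation}\label{small}
\int_{|z|\le2a}h^2+h'^2\les a^3 .
\end{equation}
Let $\chi$ be radial, equal to $0$ for $|z|\le a$ and to $1$ for $|z|\ge2a$, with $|\na\chi|\les1/a$. Then
\[
\langle\cL(\mu h),\chi h'\rangle-\langle\cL^0(\mu\chi h),h'\rangle=\int\mu\chi(\Psi_lh'-\Psi_mh)=\mathbb K_{ml}-\mathbb K^\eps_{ml}+O(a).
\]
On the left, the magnetic terms cancel. The terms coming from $Q(\cdot,\mu)$ contain no derivatives, and differ by $O(a^{3/2})$ by \eqref{small}. Since $\Phi\na\chi=0$, what remains is
\[
\nu_-\int\mu\na\chi\cdot\sigma(h'\na h-h\na h')+\nu_{+-}\int\mu\na(\chi h')\cdot(A^{\eps'}-\Phi)\na h .
\]
The first integral is $O(a^{1/2})$ by \eqref{small}. Taylor's formula and the evenness of $\mu$ give $|A^{\eps'}-\Phi|\les\eps^2|z|^{-3}$ for $|z|\ge a$. So the second integral is $O(\eps^2a^{-3})$. Both are $O(\eps^{1/4})$.
\end{proof}

\section{The approximate solution}\label{s:approx}

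\subsection{Setup}
We choose the vector $U$ of fluid unknowns according to the regime. In the Poisson case, $B$ is not an unknown, and $E$ ranges over gradients.

In regime (B), $U=(n_+,u,p_+,E,B,y_1,y_2)$, with $y_1=\ln p_-$ and $y_2=\ln\theta_-$.

In regime (O), $U=(n_\pm,u,\theta_+,E,B,y)$, with $\theta_-=\theta_++y/\lambda$.

In regime (I), $U=(n_+,u,p_+,\phi,\Theta,y_1,y_2)$. Here $\Theta=\Theta(t)$, the $y_i$ have zero mean in $x$, and
\[
\theta_-^{-1}=\Theta^{-1}-\lambda y_2,\qquad n_-=(\theta_-/\Theta)^{3/2}\exp(\phi/\theta_-+\lambda y_1).
\]
Differentiating these formulas gives
\begin{equation}\label{XI}
\mathsf X=\lambda\,\mathsf C\binom{\na y_1}{\na y_2},\qquad\mathsf C=\begin{pmatrix}I&(\frac52\theta_--\phi)I\\0&\theta_-I\end{pmatrix}.
\end{equation}

Let $U^0$ be the given fluid solution in these variables. In regime (O) we take $y^0=0$. In regime (I), $y^0$ is defined by \eqref{ell} below.

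We consider families, indexed by $\ka$, of smooth functions on $[0,T]\times\mathbf T^3$ with values in a Euclidean space, $\cX_\pm$ or $\cY_-$. Such a family is $O(\omega)$ if each seminorm of each $(t,x)$ derivative is $\les\omega$, uniformly in $(t,x)$. A triple $\mathbf U=(U,g_-,g_+)$ is \emph{admissible} if $U-U^0=O(\vt)$ and $g_\pm=O(1)$ in $\cX_\pm$.

A $\ka$-dependent map $\mathcal N$ is \emph{regular} if, for admissible triples, $\mathcal N(\mathbf U)=O(1)$, and $\mathbf U-\mathbf U'=O(\omega)$ implies $\mathcal N(\mathbf U)-\mathcal N(\mathbf U')=O(\omega)$. We write $\cO(\omega)$ for $\omega$ times a regular map. Regularity is preserved by $(t,x)$ derivatives, smooth functions of the fluid variables, continuous multilinear maps, and $\cL^{-1}$. The unknowns were chosen so that, in all three regimes,
\begin{equation}\label{regular}
\mathsf Y:=\frac\ka\rho\mathsf X,\qquad\frac\eps\rho(1-\tau),\qquad\frac B\lambda\qquad\text{are regular functions of }U.
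\end{equation}

\begin{lemma}\label{structure}
The right side of \eqref{gminus} is $-\sqrt{\theta_-}\,\mu\Psi\cdot\mathsf Y+\cO(\vt)$ in $\cY_-$. The right side of \eqref{gplus} is a regular function of $(U,g_-)$ plus $\cO(\vt)$, in $\cX_+$. The terms \eqref{extra} and $\mathcal Q^{\rm k}-\mathcal Q$ are $\cO(\vt)$.
\end{lemma}
\begin{proof}
In \eqref{gminus}, use \eqref{Tmu}, \eqref{regular} and Lemma \ref{maps}. The term containing $A^{\eps'}[\na\mu]$ is $\cO(\eps^{1/2}+\rho)$. All other error terms carry a factor $\ka$, $\rho$ or $\eps\ka/\rho=\vs$.

For \eqref{gplus}, formula \eqref{flux} gives
\[
\frac1\ka\int\mathcal J\,dz=\frac\rho\ka f_+\big(\Phi*(\na+z)g_-\big)(\eps'w)-(\Phi*f_-)(\eps'w)\Big\{\frac{\eps'}\ka(1-\tau)w\mu+\eps'(\tau\na+w)g_+\Big\}.
\]
A $w$ derivative of either convolution acts as $\eps'\na_z$ on $g_-$ or $f_-$. A derivative in $\tau$ acts as a multiple of $w\cdot\na_w$. By \eqref{regular}, the expression is therefore regular in $\cX_+$. It contains $g_+$ only with a factor $\rho$ or $\eps$.

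The claim for \eqref{extra} is immediate. In $\mathcal Q^{\rm k}$, the first term of \eqref{flux} contributes a regular multiple of
\[
\int A^{\eps'}[\na\mu]\cdot(\na+z)g_-\,dz+\cO(\ka)=\cO(\eps^{1/2}+\ka).
\]
The other terms contribute
\[
\lambda n_+n_-\theta_-^{-3/2}(\theta_--\theta_+)\int\mu\,w\cdot\sigma(\eps'w)w\,dw+\cO(\eps).
\]
The integral equals $\operatorname{tr}\sigma(0)+\cO(\eps)=\sqrt{8/\pi}+\cO(\eps)$, and its prefactor is regular.
\end{proof}

We apply the inverses of Lemma \ref{inverse}. The parts of \eqref{gminus} and \eqref{gplus} in the range of $I-P_\pm$ then take the form
\begin{equation}\label{fix1}
g_-=\Gamma_-(U)+\vt\mathcal N_-(\mathbf U),\qquad g_+=\Gamma_+(U,g_-)+\vt\mathcal N_+(\mathbf U).
\end{equation}
All four maps are regular, and $\Gamma_-(U)=-\sqrt{\theta_-}\cL^{-1}(\mu\Psi\cdot\mathsf Y)$. Substituting the first equation into \eqref{kinflux}, and using Lemma \ref{coeff}, we get
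\begin{equation}\label{fluxes}
\binom{j^{\rm k}}{q^{\rm k}/\theta_-}=-\frac\rho\eps p_-\mathbb K^\eps\mathsf Y+\cO(\vt)=-\frac{p_-}\lambda\mathbb K\mathsf X+\cO(\vt).
\end{equation}
After this substitution, the moments \eqref{mom} are the residuals of \eqref{brag}--\eqref{closure}, up to $\cO(\vt)$.

\subsection{The macroscopic equations}
In regimes (B) and (O), the \emph{macroscopic equations} are \eqref{field} and the vanishing of \eqref{mom}, after the substitution \eqref{fluxes}. In regime (I), we make three changes. We replace \eqref{field} by $-\Delta\phi=4\pi(n_+-n_-)$. We subtract $\phi$ times the electron mass equation from the electron energy equation. Finally, we impose the electron mass equation only modulo its mean in $x$. That mean follows from the ion mass equation and Poisson's equation.

\begin{lemma}\label{fluid}
The macroscopic equations have the form
\begin{equation}\label{fix2}
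\mathfrak F(U)=\vt\mathcal N_0(\mathbf U),
\end{equation}
where $\mathcal N_0$ is regular, $\mathfrak F$ is smooth and independent of $\ka$, and $\mathfrak F(U^0)=0$. The linearization $\mathfrak L$ of $\mathfrak F$ at $U^0$ has a continuous right inverse $\mathfrak L^{-1}$ on $C^\infty([0,T]\times\mathbf T^3)$. In regimes (B) and (O), adding an element of its range to $U^0$ does not change $(n_\pm,E,B)$ at $t=0$.
\end{lemma}
\begin{proof}
\textbf{Regime (B):} Here $\mathfrak F$ is the Braginskii operator. Divide the electron energy equation by $\theta_-$, and subtract $\frac52$ times the electron mass equation. The two electron equations become
\[
n_-\begin{pmatrix}1&-1\\-1&5/2\end{pmatrix}\pa_ty-\lambda^{-1}\na\cdot(p_-\mathbb K\na y)=\text{a smooth function of }(U,\na U),
\]
which depends also on $x$ if $B$ is given. The first matrix is positive definite. By Lemma \ref{coeff}, this system is strongly parabolic.

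The equations for $V=(p_+,u,n_+p_+^{-3/5},E,B)$ are symmetric hyperbolic. Their sources are smooth functions of $(U,\na y)$, possibly composed with $\Pi$. Let primes denote variations, and let $S$ be the source in the linearized system. Integrating by parts once in the parabolic equations, we find an energy $\mathcal E_m\sim\|U'\|^2_{H^m}$ and a constant $c_0>0$ with
\[
\frac d{dt}\mathcal E_m+c_0\|\na y'\|_{H^m}^2\les\|U'\|_{H^m}\|\na y'\|_{H^m}+\|U'\|^2_{H^m}+\|S\|^2_{H^m}.
\]
The Galerkin method gives a smooth solution with zero initial data. Its time derivatives are bounded by using the equations.

\textbf{Regime (O):} Now $1/\lambda\le\vt$. Thus $j,q$ and $\theta_--\theta_+$ are $\cO(\vt)$, and
\[
\mathcal Q=\sqrt{8/\pi}\,n_+n_-\theta_+^{-3/2}y+\cO(\vt).
\]
Dropping the errors defines $\mathfrak F$. Adding the two energy equations gives \eqref{one}, which is symmetric hyperbolic in $(p,u,n_\pm p^{-3/5},E,B)$. The ion energy equation then determines $y$ algebraically, and gives $y=0$ on solutions of \eqref{one}. The linearized problem is solved in the same order.

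\textbf{Regime (I):} Now $\lambda\le\vt$. Put $n=e^{\phi/\Theta}$. The quantities $n_--n$, $\theta_--\Theta$, $\mathcal Q$ and $\na p_-+n_-E$ are all $\cO(\lambda)$. Dropping them, we find that $\mathfrak F(U)=0$ consists of the first four equations of \eqref{ion}, together with
\begin{equation}\label{ell}
\begin{gathered}
\pa_tn+\na\cdot(nu+j)=0\quad\text{modulo its mean},\\
\pa_t(\tfrac32n\Theta)-\phi\pa_tn+\na\cdot\{(\tfrac52\Theta-\phi)nu+\hat q\}=0,\\
\binom j{\hat q}=-n\Theta\,\mathsf C^T\mathbb K\mathsf C\,\na y,\qquad\hat q=q+(\tfrac52\Theta-\phi)j .
\end{gathered}
\end{equation}
Here $\mathsf C$ and $\mathbb K$ are evaluated at $(n_-,\theta_-)=(n,\Theta)$. By the Lax-Milgram theorem, the mean-free parts of \eqref{ell} determine a unique smooth $y$ with zero mean. The only condition left is
\begin{equation}\label{mean}
\int\{\pa_t(\tfrac32n\Theta)-\phi\pa_tn\}dx=0 .
\end{equation}
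Given the first four equations of \eqref{ion}, the ion energy plus the field energy has time derivative $-\int\phi\pa_tn$. So \eqref{mean} is the last equation of \eqref{ion}. This defines $y^0$, and $\mathfrak F(U^0)=0$.

In the linearized problem we solve for $y'$ last, since it occurs only in the mean-free parts of \eqref{ell}. Put
\[
n'=n\Big(\frac{\phi'}\Theta-\frac{\phi\Theta'}{\Theta^2}\Big),\qquad e'(t)=\int\{\tfrac32(n'\Theta+n\Theta')-\phi n'\}dx .
\]
The linearization of \eqref{mean} is $\frac{de'}{dt}+\int(n'\pa_t\phi-\phi'\pa_tn)=S(t)$.

We claim that $e'$ and the linearized Poisson equation determine $(\phi',\Theta')$ at each time. Given $\Theta'$, that equation determines $\phi'$, since $-\Delta+4\pi n/\Theta$ is invertible. This leaves one scalar linear equation for $\Theta'$, so it suffices to prove uniqueness. If $\Delta\phi'=4\pi n'$, then $\int n'=0$, and
\[
\frac{\Theta'}{\Theta^2}e'=\int\Big\{\frac32n\frac{\Theta'^2}{\Theta^2}+\frac{n'^2}n+\frac{|\na\phi'|^2}{4\pi\Theta}\Big\}dx .
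\]
Hence $e'=0$ forces $\Theta'=0$ and $\phi'=0$, which proves the claim.

It follows that $|\Theta'|+\|\phi'\|_{H^{m+2}}$ is bounded by $|e'|+\|n_+'\|_{H^m}$ and the source. So the system for $(n_+',u',p_+',e')$ is a bounded perturbation of a symmetrizable hyperbolic system, in every $H^m$. We solve it with zero initial data.
\end{proof}

\subsection{The iteration}
Write $M_+=M[n_+,u,\theta_+]$ and $M_-=M[n_-,\eps u,\theta_-]$.

\begin{proposition}\label{approx}
For each $N$ there is an admissible triple, with $g_--\Gamma_-(U)=O(\vt)$, for which the functions $F^a_\pm=M_\pm+G_\pm$ of \eqref{ansatz} and the fields $(E^a,B^a)$ have the following properties.

(i) The residuals of \eqref{field} are $O(\ka^N)$. At $t=0$, Gauss's law holds up to $O(\ka^N)$, and $\na\cdot B^a=0$. For each derivative $\pa$ in time, space and velocity, there is a $C$ independent of $N$ with
\[
|\pa r_\pm|\les\ka^{N-C}M_\pm^{1/2},\qquad|\pa G_\pm|\les\ka^{-C}M_\pm^{1/2}.
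\]

(ii) For every $s<1$, we have $|G_\pm|\les\vs^{1/2}M_\pm^s$. Moreover,
\begin{equation}\label{Gbd}
\int M_+^{-3/2}(G_+^2+|\na G_+|^2)\,dv\les\ka^2,\qquad\int M_-^{-3/2}(G_-^2+|\na G_-|^2_{I+A_-})\,d\xi\les\rho^2 .
\end{equation}

(iii) With $\Theta:=1$ in regimes (B) and (O),
\begin{equation}\label{prep}
|\mathsf X|+|\theta_--\Theta|\les\eps/\vs,\qquad\lambda|\theta_+-\theta_-|\les1 .
\end{equation}
\end{proposition}
\begin{proof}
Let $\mathfrak R(U)=\mathfrak F(U)-\mathfrak L(U-U^0)$. Starting from $\mathbf U_0=(U^0,0,0)$, define in this order
\begin{align*}
U_{l+1}&=U^0+\mathfrak L^{-1}\{\vt\mathcal N_0(\mathbf U_l)-\mathfrak R(U_l)\},\\
g_{-,l+1}&=\Gamma_-(U_{l+1})+\vt\mathcal N_-(\mathbf U_l),\\
g_{+,l+1}&=\Gamma_+(U_{l+1},g_{-,l+1})+\vt\mathcal N_+(\mathbf U_l).
\end{align*}
Since $\mathfrak R$ vanishes to second order at $U^0$, it is $\cO(\vt)$ on admissible triples. By induction, each $\mathbf U_l$ is admissible, and $\mathbf U_{l+1}-\mathbf U_l=O(\vt^l)$. Each step loses derivatives and Gaussian decay. This is harmless, since all seminorms are available and we take finitely many steps.

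For $l\gamma\ge N$, the triple $\mathbf U_{l+1}$ satisfies \eqref{fix1} and \eqref{fix2} up to $O(\ka^N)$. Applying $\cL$ and $L$ to \eqref{fix1}, we see that \eqref{gplus} and \eqref{gminus} hold up to $O(\ka^N)$ modulo $P_\pm$. In particular, the electron momentum equation holds to this order, because $P_-$ has even range. By \eqref{fix2} and the first equation of \eqref{fix1}, the moments \eqref{mom} are $O(\ka^N)$. Together these control $P_\pm$ of the residuals. Each velocity derivative costs at most $\eps^{-1}$, so Sobolev embedding gives the bounds in (i).

In regime (I), $E^a$ is a gradient, and \eqref{field} follows from Poisson's equation and the mass equations. In the other regimes, \eqref{gauss} holds exactly at $t=0$ by Lemma \ref{fluid}.

The bounds \eqref{Gbd} follow from $g_\pm=O(1)$. Agmon's inequality $\|f\|^2_{L^\infty}\les\|f\|_{H^1}\|f\|_{H^2}$ gives $|g_-|\les\eps^{-1/2}\mu^s$, which completes (ii). Part (iii) follows from the choice of unknowns and \eqref{XI}.
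\end{proof}

\section{Estimates on the remainder}\label{s:stab}

\subsection{Stability of the approximate solution}
Write the right side of \eqref{kin} as $\cC(F,F)$. The bilinear operator $\cC(H,R)$ has $H$ in the first slot of each collision operator. Let $\cV'[E,B]$ be the part of $\cV=\cV[E,B]$ that is linear in the fields. We study
\begin{equation}\label{lin}
\begin{gathered}
\{\pa_t+\cV[E,B]\}R+\cV'[\tilde E,\tilde B]F^a-\cC(F^a,R)-\cC(R,F^a)=S,\\
\pa_t\tilde E-c\,\na\times\tilde B+4\pi\Pi J[R]=S_E,\qquad\pa_t\tilde B+\na\times\tilde E=S_B .
\end{gathered}
\end{equation}
In the Poisson case, $\tilde E$ and $S_E$ are gradients, $B=B^a$, and $\tilde B=S_B=0$. Put
\[
\delta=(\eps\ka)^2,\qquad\eta=\delta^{20},\qquad|S|_{k,*}=\sup\{\langle S,\jb v^{2k}R'\rangle:|R'|_k\le1\}.
\]
For $Z=(R,\tilde E,\tilde B)$, let
\[
[Z]_k^2=\sup_{t\le T}\int\{\|R\|_k^2+|\tilde E|^2+|\tilde B|^2\}dx+\int_0^T\!\!\int|R|_k^2\,dx\,dt .
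\]
From now on, the exponents $C$ in $\ka^{-C}$ depend only on $\alpha$, which is $1$ in regime (B). In particular, they do not depend on $N$.

\begin{proposition}\label{stab}
Let $7\le k\le16$. Let $(E,B)\in L^\infty_tH^3_x$ satisfy $|E-E^a|+|B-B^a|\le\delta$. For small $\ka$, the Cauchy problem for \eqref{lin} has a unique solution with $[Z]_k<\infty$, whenever the right side below is finite. It is continuous in time, and
\[
[Z]_k^2\le\ka^{-C}\Big(\int\{\|R\|_k^2+|\tilde E|^2+|\tilde B|^2\}\Big|_{t=0}dx+\int_0^T\!\!\int\{|S|_{k,*}^2+|S_E|^2+|S_B|^2\}dx\,dt\Big).
\]
\end{proposition}

The point is that the loss is a power of $\ka$, and not an exponential of one.

\subsection{Setup}
From here on, $m_\pm$ denote the weights
\[
m_+=\jb v^{-2k},\qquad m_-=\jb{\delta\xi}^{-2k},\qquad\text{and we set}\quad W_\pm=M_\pm+\eta m_\pm,\quad R_\pm=W_\pm h_\pm .
\]
The projections $h^\perp$ and $h^\flat$ are now taken with respect to $M_\pm$, that is, in the variables $w$ and $z$. For either species, at fixed $(t,x)$, let
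\[
\|h\|^2=\int Wh^2,\qquad|h|^2=\int W|\na h|^2_\sigma+\int M\jb v^{-1}h^2 .
\]
Define
\begin{gather*}
e=\|h_+\|^2+\|h_-\|^2+\frac{|\tilde E|^2+|\tilde B|^2}{4\pi\Theta},\qquad\fd_+=|h_+^\perp|,\qquad\fd_-^2=|h_-^\flat|^2+\sum_\pm\int W_\pm|\na h_\pm|^2_{A_\pm},\\
\mathscr D=\frac{\fd_+^2}\vs+\frac{\fd_-^2}{\eps\vs},\qquad\Xi=e^{1/2}+\fd_++\fd_- .
\end{gather*}
The macroscopic parts of $h_\pm$ are polynomials with coefficients $\les\|h_\pm\|$. Hence $|h_\pm|\les\Xi$.

For $|v|\ge|\ln\ka|$ we have $\jb v^3M\le\delta\eta m$. So for any $h$,
\begin{equation}\label{moment}
\int M\jb v^3h^2\les|\ln\ka|^4|h|^2+\delta\|h\|^2 .
\end{equation}
Since $\eta\jb v^{13}m\les\delta^7$, we also have
\begin{equation}\label{R5}
\|\eta mh\|_5\les\delta^3\|h\|,\qquad\|\na(\eta mh)\|_5\les\delta^3\Xi,\qquad\|R\|_5+\|\na R\|_5\les\Xi .
\end{equation}
Next, $|\na W_\pm|_\sigma\les W_\pm$ and $|\na W_+|_{A_+}\les W_+$. By \eqref{Aeps}, $|\na W_-|_{A_-}\les\eps(1+|\xi|^{-1/2})W_-$. With Hardy's inequality on the unit ball, these give
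\begin{equation}\label{RW}
\begin{gathered}
\int\frac{|\na R_\pm|_\sigma^2+R_\pm^2}{W_\pm}+\int\frac{|\na R_+|^2_{A_+}}{W_+}+\int\frac{W_-h_-^2}{|\xi|}\les\Xi^2,\\
\int\frac{|\na R_-|^2_{A_-}+\eps^2|\xi|^{-1}R_-^2}{W_-}\les\fd_-^2+\eps^2\Xi^2 .
\end{gathered}
\end{equation}

We call a term \emph{acceptable} if, for every $\iota>0$, it is at most $\iota\mathscr D+C_\iota e$ for all small $\ka$. The following are acceptable:
\begin{equation}\label{accept}
\Xi^2,\qquad\eps^{-1}\fd_-^2,\qquad|\ln\ka|^4(\fd_+^2+\vs^{-1}\fd_-^2),\qquad\vs^{-1}\fd_-\Xi .
\end{equation}
For the last one, note that $\vs^{-1}\fd_-\Xi\le\iota\fd_-^2/(\eps\vs)+C_\iota(\eps/\vs)\Xi^2$, and $\eps\le\vs$.

\subsection{Energy estimates}
\begin{proof}[Proof of Proposition \ref{stab}]
Multiply the first equation of \eqref{lin} by $h$, and integrate in $x$ and velocity. The transport part gives
\[
\frac12\frac d{dt}\iint Wh^2+\frac12\iint h^2(\pa_t+\cV)W .
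\]
We estimate the other terms at fixed $(t,x)$.

\medskip\noindent\textbf{Step 1 (transport):} For the ions, $|(\pa_t+\cV_+)W_+|\les\jb v^3M_++\eta m_+$. This is acceptable by \eqref{moment}. For the electrons, the magnetic term annihilates $m_-$, so $|\cV_-m_-|\les(\delta/\eps)m_-$. By \eqref{Tmu} and the hypothesis on $(E,B)$,
\[
(\pa_t+\cV_-)M_-=\eps^{-1}\sqrt{\theta_-}\,M_-\Psi(z)\cdot\mathsf X+O(\jb\xi^2M_-).
\]
The error is again acceptable by \eqref{moment}. In the main term, $\Psi$ is odd in $z$, while $h_--h_-^\flat$ is even. So the purely macroscopic contribution vanishes. By \eqref{prep} and \eqref{moment},
\[
\frac{|\mathsf X|}\eps\Big|\int M_-\Psi h_-^2\Big|\les\vs^{-1}\{\fd_-\Xi+|\ln\ka|^4\fd_-^2+\delta e\},
\]
which is acceptable.

\medskip\noindent\textbf{Step 2 (fields):} Let $b=\int(\xi-\eps u)M_-h_-$. Then $|b|\les\fd_-$, and $J[R]=-b/\eps+O(e^{1/2})$. The ion term $\langle\cV_+'F^a_+,h_+\rangle$ is $O(e)$. For the electrons,
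\[
\langle\cV'_-M_-,h_-\rangle=\frac{(\tilde E+u\times\tilde B)\cdot b}{\eps\theta_-},
\]
and
\[
\langle\cV_-'G_-,h_-\rangle=-\frac1\eps\langle(\tilde E+u\times\tilde B)\cdot\na G_-,h_-\rangle-\frac1{\eps^2}\langle((\xi-\eps u)\times\tilde B)\cdot\na G_-,h_-^\flat\rangle .
\]
In the last term we used that $h_--h_-^\flat$ is radial about $\eps u$. Now add the energy identity for the fields, divided by $4\pi\Theta(t)$. By \eqref{Gbd}, the coupling terms sum to
\[
\frac1\eps\Big(\frac1\Theta-\frac1{\theta_-}\Big)\tilde E\cdot b+O(\eps^{-1}|\tilde B|\fd_-+e).
\]
We have $\tilde B=0$ in regime (I), and $\vs\les\eps$ in the other two regimes. By \eqref{prep}, the sum is $\les\vs^{-1}\fd_-\Xi+e$, which is acceptable.

\medskip\noindent\textbf{Step 3 (collisions, Maxwellian part):} We split $F^a=M+G$ and $R=Mh+\eta mh$. First consider $\langle\cC(M,Mh)+\cC(Mh,M),h\rangle$. Self-collisions give $-\ka^{-1}\mathfrak a_+-(\eps\ka)^{-1}\mathfrak a_-$, where $\mathfrak a_\pm\ge0$ is the quadratic form in \eqref{guo} for $M_\pm$.

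Let $Y=\na h_--\eps\na h_+$, and let $I=\iint M_+M_-|Y|^2_\Phi$ with $\Phi=\Phi(\xi-\eps v)$. Since this matrix annihilates $(\xi-\eps u)-\eps(v-u)$, ion-electron collisions give exactly
\[
-\frac I{\eps\ka}-\frac1\ka\Big(\frac1{\theta_+}-\frac1{\theta_-}\Big)\iint M_+M_-(h_++h_-)\,(v-u)\cdot\Phi Y .
\]
By Cauchy-Schwarz, this is at most
\[
-\frac I{2\eps\ka}+C\lambda|\theta_+-\theta_-|^2\Big(\int M_+\jb v^2h_+^2+\int\frac{M_-h_-^2}{|\xi|}\Big).
\]
The second term is acceptable by \eqref{prep}, \eqref{moment} and \eqref{RW}.

Now expand $I$. By \eqref{FGbound}, the cross term satisfies
\[
\eps\Big|\int M_-\na h_-\cdot A^\eps[M_+\na h_+]\Big|\les\eps|h_+|\int M_-|\xi|^{-1/2}|\na h_-|_{A_-}.
\]
Young's inequality then gives
\begin{equation}\label{Ilow}
\sum_\pm\int M_\pm|\na h_\pm|^2_{A_\pm}\les I+\eps^2\Xi^2 .
\end{equation}

\medskip\noindent\textbf{Step 4 (collisions, tails):} By \eqref{tri} and \eqref{R5}, $|\langle\cC(\eta mh,M),h\rangle|\les(\eps\ka)^{-1}\delta^3\Xi^2$. This is acceptable.

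Each of the four operators in $\cC(M,\cdot)$ has the form $\na\cdot(a\na-d)$ with $a\ge0$, and
\[
\langle\na\cdot(a\na(mh)-dmh),h\rangle\le-\frac12\int m|\na h|_a^2+\frac12\int\zeta h^2,\qquad\zeta=\frac{|\na m|^2_a}m-d\cdot\na m-m\na\cdot d .
\]
We claim that $\eta\zeta\les\delta W$. The last term is then acceptable, even with the factor $(\eps\ka)^{-1}$.

For the electrons, $|a|+|d|\les\eps^{-1}$, and in fact $|d|\les1$. Also $|\na m_-|\les\delta m_-$. Finally, $-\na\cdot d$ equals $8\pi M_-$ or $8\pi\eps^{-1}M_+(\xi/\eps)$, and both are $\les\eps^{-1}M_-$. This proves the claim for the electrons.

For the ions, $a=\Phi*M_+$ or $a=\eps(\Phi*M_-)(\eps v)$. Let $\theta$ be $\theta_+$ or $\theta_-$ accordingly. In both cases, $v-u$ is an eigenvector of $a$, with eigenvalue $\ell>0$ say. The other eigenvalues are $\les\jb v^2\ell$, and $d=-\ell(v-u)/\theta$. The function $-\na\cdot d$ equals $8\pi M_+$ or $8\pi\eps M_-(\eps v)$, so it decreases in $|v-u|$. It is therefore at most its average over the ball of radius $|v-u|$ about $u$. By the divergence theorem, that average is $3\ell/\theta$. Since $|v|_a^2\les\jb v^2\ell$, we obtain
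\[
\zeta\le\frac{\ell m_+}\theta\{3-2k+O(\jb v^{-1})\}.
\]
This is negative for large $|v|$, and is $\les M_+$ for bounded $|v|$. The claim follows.

\medskip\noindent\textbf{Step 5 (the dissipation):} Up to a positive constant, Steps 3 and 4 have produced the dissipation $\ka^{-1}\mathcal G_++(\eps\ka)^{-1}\mathcal G_-$, where
\[
\mathcal G_+=\mathfrak a_++\eta\int m_+|\na h_+|^2_\sigma,\qquad
\mathcal G_-=\mathfrak a_-+I+\eta\int m_-|\na h_-|_\sigma^2+\eta\sum_\pm\int m_\pm|\na h_\pm|^2_{A_\pm}.
\]
The macroscopic part of $h$ contributes at most $C\delta^2e$ to $\eta\int m|\na h|_\sigma^2$. So \eqref{guo}, Lemma \ref{coercive} and \eqref{Ilow} give
\[
\fd_+^2\les\mathcal G_++\delta^2e,\qquad\fd_-^2\les\mathcal G_-+\eps^2\Xi^2 .
\]
As $\ka\le\vs$ and $\eps\le\vs$, we conclude that $\mathscr D\les\ka^{-1}\mathcal G_++(\eps\ka)^{-1}\mathcal G_-+\Xi^2$.

\medskip\noindent\textbf{Step 6 (correctors):} The sum $Q(G,R)+Q(R,G)$ annihilates the collision invariants. So we may test it with $h_+^\perp$ or $h_-^\flat$. From \eqref{tri}, \eqref{Gbd}, \eqref{R5} and \eqref{RW},
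\begin{align*}
\ka^{-1}|\langle Q(G_+,R_+)+Q(R_+,G_+),h_+^\perp\rangle|&\les\Xi^2,\\
(\eps\ka)^{-1}|\langle Q(G_-,R_-)+Q(R_-,G_-),h_-^\flat\rangle|&\les\vs^{-1}\fd_-\Xi,\\
(\eps\ka)^{-1}|\langle Q_{+-}(G_+,R_-),h_-\rangle|&\les\eps^{-1}\fd_-(\fd_-+\eps\Xi),\\
(\eps\ka)^{-1}|\langle Q_{+-}(R_+,G_-),h_-\rangle|+\ka^{-1}|\langle Q_{-+}(G_-,R_+),h_+\rangle|&\les\vs^{-1}\fd_-\Xi,\\
\ka^{-1}|\langle Q_{-+}(R_-,G_+),h_+\rangle|&\les\Xi^2 .
\end{align*}
Here we used $\rho/(\eps\ka)=1/\vs$, and in the last line $|A_+|\les\eps^2$. All of these are acceptable by \eqref{accept}.

\medskip\noindent\textbf{Step 7 (conclusion):} We have $\ka^C\jb v^{2k}\le W^{-1}\le\ka^{-C}\jb v^{2k}$ and $|\na W|_\sigma\les W$. Hence $\|h\|$ and $\|R\|_k$ are comparable up to factors $\ka^{-C}$. Likewise $|R|_k\le\ka^{-C}\Xi$, and $|\langle S,h\rangle|\le\ka^{-C}|S|_{k,*}\Xi$. Collecting the previous steps, we get
\[
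\frac d{dt}\int e\,dx+c_0\int\mathscr D\,dx\le C_0\int e\,dx+\ka^{-C}\int\{|S|^2_{k,*}+|S_E|^2+|S_B|^2\}dx,
\]
where $c_0,C_0>0$ are independent of $\ka$. Gr\"onwall's inequality gives the estimate.

Existence at fixed $\ka$ is standard. By \eqref{FGbound} and \eqref{Gbd}, $\Phi*F^a_\pm\ge\frac12\Phi*M_\pm$. So $-\cC(F^a,\cdot)$ satisfies a G\aa rding inequality for $|\cdot|_k$. Lions' theorem then solves the Fokker-Planck equation $\{\pa_t+\cV-\cC(F^a,\cdot)\}R=S$, as in \cite[Appendix A]{De}. Continuity in time and the energy identity follow by mollification, since $(E,B)$ is Lipschitz in $x$. For this we use radial cutoffs in velocity, which commute with the magnetic terms.

The other terms are bounded perturbations of this equation and of the vacuum field equations. Indeed, in $\cC(R,F^a)$ the derivatives of $R$ can be moved onto $\Phi$, using $\pa_i\pa_j\Phi_{ij}=-8\pi\delta_0$, and $F^a$ is a Schwartz function of velocity. Duhamel's formula completes the proof.
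\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

Let $N_1$ be large, depending only on $\alpha$. Take $N$ in Proposition \ref{approx} much larger than $N_1$.

\medskip\noindent\textbf{Step 1 (initial data):} Let $0\le\chi\le1$ be a smooth cutoff, equal to one on the unit ball and supported in the ball of radius two. At $t=0$, set
\[
F_{\pm,in}=M_\pm+\chi\big(\,\cdot\,/K|\ln\ka|^{1/2}\big)G_\pm .
\]
Fix $K$ large. By Proposition \ref{approx}(i), $F_{in}-F^a(0)$ is then $O(\ka^N)$ in $H^3_x$ for the norm $\|\cdot\|_{16}$. On the support of the cutoff, part (ii) gives
\[
|G_\pm|/M_\pm\les\vs^{1/2}\ka^{-C_1(1-s)K^2},
\]
where $C_1$ depends only on $U^0$. For $s$ close to $1$ this tends to zero. Hence $F_{\pm,in}>0$.

Next, multiply $F_{-,in}$ by a constant $1+O(\ka^N)$, so that the total charge vanishes. Add a gradient of size $O(\ka^N)$ in $H^3$ to $E^a(0)$, so that \eqref{gauss} holds exactly. Keep $B_{in}=B^a(0)$.

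\medskip\noindent\textbf{Step 2 (higher derivatives):} Put $k_l=16-3l$, and
\[
\|Z\|_{\mathfrak E}=\sum_{l=0}^3[\na_x^lZ]_{k_l}.
\]
Suppose that $(E,B)$ is bounded in $L^\infty_tH^3_x$. Apply $\na_x^l$ to \eqref{lin}, using difference quotients. For $1\le l\le3$, Sobolev embedding gives
\[
\|[\na_x^l,f]g\|_{L^2_x}\les\|f\|_{H^3_x}\|g\|_{H_x^{l-1}} .
\]
Also $\|\jb v\na_vR\|_{k_l}\les|R|_{k_{l-1}}$. So the commutator with $\cV$ is a source of size at most $\ka^{-C}\sum_{l'<l}[\na_x^{l'}Z]_{k_{l'}}$.

By \eqref{tri} and $A_\pm\les\eps^{-1}\sigma$, we have
\begin{equation}\label{bil}
|\cC(H,R)|_{k,*}\le\ka^{-C}(\|H\|_7|R|_k+|H|_7\|R\|_k).
\end{equation}
The terms in which derivatives fall on $F^a$ therefore obey the same bound, by Proposition \ref{approx}(i). By induction on $l$, Proposition \ref{stab} holds for $\|Z\|_{\mathfrak E}$, with the corresponding norms of the data and the sources.

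\medskip\noindent\textbf{Step 3 (fixed point):} We look for a solution of the form
\[
(F,E,B)=(F^a,E^a,B^a)+Z .
\]
Then $Z$ must solve \eqref{lin}, with these fields $(E,B)$ in $\cV$ and with $S=\cC(R,R)-r$. The sources $S_E$ and $S_B$ are minus the residuals of \eqref{field}.

Given $Z$ with $\|Z\|_{\mathfrak E}\le\ka^{N_1}$, let $\mathcal S(Z)$ solve the linear problem with these coefficients and sources, and with the data of Step 1. For $N_1$ large, the hypothesis of Proposition \ref{stab} holds. Use \eqref{bil} and the product estimate $\|fg\|_{H^l}\les\|f\|_{H^3}\|g\|_{H^l}$, valid for $l\le3$. This gives
\[
\|\mathcal S(Z)\|_{\mathfrak E}\le\ka^{-C}(\ka^{2N_1}+\ka^N)\le\ka^{N_1}.
\]

Take $Z_1,Z_2$ in this ball, and let $\hat R$ be the kinetic part of $\mathcal S(Z_2)$. The difference $\mathcal S(Z_1)-\mathcal S(Z_2)$ solves \eqref{lin}, with the fields of $Z_1$ in $\cV$, zero data, and source
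\[
\cC(R_1,R_1)-\cC(R_2,R_2)-\cV'[\tilde E_1-\tilde E_2,\tilde B_1-\tilde B_2]\hat R .
\]
We put the differences in $L^2_x$ and the other factors in $L^\infty_x$. This is possible because $H^2_x\subset L^\infty_x$ and $k_2=10$. We obtain
\[
[\mathcal S(Z_1)-\mathcal S(Z_2)]_7\le\ka^{N_1-C}[Z_1-Z_2]_7\le\tfrac12[Z_1-Z_2]_7 .
\]
The ball is complete for $[\cdot]_7$, by weak lower semicontinuity. So $\mathcal S$ has a fixed point. It is continuous in time by the linear theory, and it gives a solution of \eqref{kin}--\eqref{field} on $[0,T]$. The constraints \eqref{gauss} propagate by conservation of charge.

\medskip\noindent\textbf{Step 4 (positivity):} Since $\|F_\pm-M_\pm\|_5$ is uniformly small, \eqref{FGbound} gives $\Phi*F_\pm\ge\frac12\Phi*M_\pm$. So each $F_\pm$ solves a linear equation
\[
(\pa_t+\cV)F=\na\cdot(a\na F-dF),\qquad a\sim_\ka\sigma,\qquad|d\cdot p|\le C_\ka(t)|p|_\sigma .
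\]
Here $C_\ka\in L^2(0,T)$, because $\sup_x|R|_7\in L^2(0,T)$. Testing with $F^{\rm neg}=\min\{F,0\}$ gives
\[
\frac d{dt}\|F^{\rm neg}\|_{L^2_{x,v}}^2\les_\ka C_\ka(t)^2\|F^{\rm neg}\|^2_{L^2_{x,v}} .
\]
The data are positive, so $F_\pm\ge0$.

\medskip\noindent\textbf{Step 5 (convergence):} We have $U-U^0=O(\vt)$, $\|G_\pm\|_7\les\ka$ and $\|Z\|_{\mathfrak E}\le\ka^{N_1}$. This proves \eqref{conv1}. The contribution of $R_-$ to \eqref{conv2} is $O(\ka^{N_1}/\eps)$. For the approximate solution,
\[
\frac1\eps\int\xi F^a_-=n_-u+j^{\rm k},\qquad\frac1\eps\int\xi\frac{|\xi|^2}2F_-^a=q^{\rm k}+\frac52\theta_-(n_-u+j^{\rm k})+O(\eps).
\]
By \eqref{fluxes}, together with \eqref{XI} in regime (I), we have $(j^{\rm k},q^{\rm k})=(j^0,q^0)+O(\vt)$. This proves \eqref{conv2}. \qed

\end{document}
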